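\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\mathsf d}
\newcommand{\N}{\mathcal N}
\newcommand{\bu}{\mathbf u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ls}{\lesssim}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\title[Multidimensional stability of hypersonic shock layers]
{Multidimensional stability of hypersonic ideal-gas shock layers}
\author{Claude}
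\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B35, 76N06; Secondary 35L67, 35Q30}
\keywords{Compressible Navier--Stokes equations, ideal gas, viscous shock,
multidimensional stability, Evans function, hypersonic limit}
\begin{document}
\begin{abstract}
We prove that planar shock layers of the full ideal-gas Navier--Stokes
equations are spectrally and nonlinearly stable in every dimension $d\ge2$
once their compression ratio is large enough. The viscosity obeys Stokes'
hypothesis, and the ratio of heat conduction to viscosity lies between $1/2$
and $3/2$. The theorem covers every adiabatic index sufficiently close to one
and every Mach number above a fixed threshold, with no upper bound. Previous
evidence for the multidimensional stability of strong heat-conducting shocks
was numerical.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Planar shock layers}
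A shock front in a gas can wrinkle as well as move. For the Euler equations,
Erpenbeck \cite{Er} and Majda \cite{Ma} showed that wrinkles on a shock in a
polytropic ideal gas do not grow, whatever its strength. Viscosity and heat
conduction give the front an internal structure, constructed for all
amplitudes by Gilbarg \cite{Gi}. The inviscid theory says nothing about
wrinkles as short as the layer is thick, and it is natural to ask whether its
conclusion survives.

\subsection{From nonlinear stability to an eigenvalue problem}
Zumbrun and Serre \cite{ZS}, Zumbrun \cite{Z1,Z2}, and Nguyen \cite{Ng}
reduced this question to a spectral condition. The linearized equations must
have no decaying mode with growth rate $\Rea\lambda\ge0$ and transverse wave
number $k$, other than translation at $(\lambda,k)=0$. Gu\`es, M\'etivier,
Williams, and Zumbrun \cite{GMWZ} showed that such a condition also yields
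curved Euler shocks as small-viscosity limits.

Proofs of multidimensional stability for systems have concerned weak shocks.
Freist\"uhler and Szmolyan \cite{FS} treated artificial viscosity, Wang and
Wang \cite{WW} the isentropic equations, and Huang and Xu \cite{HX} the full
equations. For large amplitudes, Humpherys, Lyng, and Zumbrun \cite{HLZ2}
found stability by computing the Evans function for monatomic and diatomic
gases, and left a rigorous proof as an open problem.

\subsection{The strong-shock limit}
In one dimension, strong shocks have been reached by analysis. Humpherys,
Lafitte, and Zumbrun \cite{HLaZ} treated the isentropic equations through a
pressureless limit. For the full equations, \cite{HLZ1} identified a limiting
problem at infinite Mach number, and Humpherys \cite{Hu} recently proved its
stability by an energy estimate.

Two things prevent a direct passage to several dimensions. The estimate of
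\cite{Hu} uses antiderivatives of the conserved quantities, and these no
longer satisfy a closed system. Moreover, the inviscid shock loses its margin
of stability at infinite Mach number, where a zero of the Lopatinski
determinant reaches a glancing frequency; compare Freeman \cite{Fr}. A proof
that is uniform in the Mach number must find the sign of the viscous and
thermal corrections at that frequency.

\subsection{Contribution of this paper}
We prove multidimensional stability for all shocks of sufficiently large
compression ratio. This is the Newtonian regime of hypersonic flow \cite{HP},
in which the Mach number is large and the adiabatic index is close to one. We
know of no earlier proof of multidimensional stability for a large-amplitude
shock of the heat-conducting Navier--Stokes equations. No computer
calculation is used.

\subsection{Equations and normalization}
The equations in $\R^d$ are
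\begin{equation}\label{eq:ns}
\begin{gathered}
 \rho_t+\dive(\rho\bu)=0,\qquad
 \rho(\partial_t+\bu\cdot\nabla)\bu+\nabla p=\dive\mathsf S,\\
 \rho(\partial_t+\bu\cdot\nabla)e+p\dive\bu=\nu\Delta e+\mathsf S:\nabla\bu,
\end{gathered}
\end{equation}
with $p=\Gamma\rho e$, $\Gamma=\gamma-1>0$, and
$\mathsf S=\mu(\nabla\bu+\nabla\bu^T)-\frac23\mu(\dive\bu)I$. The coefficients
are constant. By scaling, the shock is at rest, the upstream density and
velocity are one, and the longitudinal viscosity is one, so that $\mu=3/4$
throughout. In terms of the Prandtl number,
$\nu=3\gamma/(4\operatorname{Pr})$, as in \cite{Hu}. A shock with upstream
Mach number $M$ has inverse compression ratio
\[
 \eps=\frac{\rho_-}{\rho_+}=\frac{\Gamma+2M^{-2}}{\Gamma+2}.
\]

\subsection{Main results}
\begin{theorem}[Spectral stability]\label{thm:main}
There is $\eps_0>0$ with the following property. Let $1/2\le\nu\le3/2$, and
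let $\gamma>1$ and $M>1$ be such that $\eps<\eps_0$. Then in every dimension
$d\ge2$, the equations \eqref{eq:ns} linearized about the shock layer have no
nonzero solution $e^{\lambda t+i\mathbf k\cdot x_\perp}f(x_1)$ with
$f\in L^2(\R)$, $\Rea\lambda\ge0$, and $(\lambda,\mathbf k)\ne0$.
\end{theorem}

In particular, there are $\gamma_0>1$ and $M_0$ such that the conclusion holds
whenever $1<\gamma<\gamma_0$ and $M>M_0$.

\begin{corollary}[Nonlinear stability]\label{cor:main}
Let $\bar{\mathcal U}$ be one of these layers, in conserved variables, and let
$\sigma$ be a sufficiently large integer depending on $d$. If
$\mathcal U_0-\bar{\mathcal U}$ is small enough in $L^1\cap H^\sigma(\R^d)$,
the solution with data $\mathcal U_0$ is global, and for $2\le p\le\infty$
\[
 \|\mathcal U(t)-\bar{\mathcal U}\|_{L^p}\le
 C(1+t)^{-\frac{d-1}2(1-\frac1p)}
 \|\mathcal U_0-\bar{\mathcal U}\|_{L^1\cap H^\sigma}.
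\]
\end{corollary}

\subsection{Discussion of the results and method}
The range of $\nu$ is $\gamma/2\le\operatorname{Pr}\le3\gamma/2$. For $\gamma$
near one it contains Becker's value $3/4$ and Eucken's estimate
$4\gamma/(9\gamma-5)$. The constant $\eps_0$ comes from a compactness argument
and is not computed. The theorem therefore does not decide the cases
$\gamma=7/5$ and $\gamma=5/3$ studied in \cite{HLZ2}.

As $\eps\to0$, the layer becomes a pressureless viscous stream that strikes a
very dense gas. At most frequencies the dense gas acts as a rigid wall, and an
energy estimate excludes eigenvalues. The exception is a surface wave with
$|\lambda|$ of order $\eps^{1/2}k$, which is neutral to leading order. We show
that it is damped. For $\eps^{1/2}\ll k\ll\eps^{-1/2}$ the damping comes from
a shear layer behind the front, and its sign is fixed by the static response
of the stream. For $k\ls\eps^{1/2}$ the wave is glancing, and the inviscid,
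viscous, and thermal terms must be compared.

Several tools are borrowed. The pressureless limit is the multidimensional
form of the one in \cite{HLaZ}. The weight $e^{-x}$ of
Section~\ref{sec:limit} is the reciprocal stress used in \cite{Hu}. Flux
variables and continuation in $k$ appear in \cite{HLZ2}. We also use the
effective viscous flux of Hoff \cite{Ho} and the particle displacement of
Frieman and Rotenberg \cite{FR}.

\subsection{Organization of the paper}
Sections~\ref{sec:profile} and~\ref{sec:spectral} describe the profile and the
eigenvalue equations. Section~\ref{sec:limit} studies the pressureless
problem, and Section~\ref{sec:high} excludes high frequencies.
Section~\ref{sec:match} matches the stream to the dense gas.
Sections~\ref{sec:imag} and~\ref{sec:glance} exclude imaginary eigenvalues,
and Section~\ref{sec:end} completes the proof.

The exclusion arguments concern a sequence of shocks with $\eps\to0$, each
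having a nonzero mode. The symbol $o(1)$ refers to this sequence, and we pass
to subsequences without comment. Constants in $\ls$ and $\asymp$ are uniform
along it. We write
\[
 L=\log(1/\eps),\qquad m=1+k,\qquad \varrho=k/m .
\]
A large integer $n$ is fixed once and for all. The exponents $C$ in $L^C$ and
$\eps^{n-C}$ do not depend on $n$.

\section{The profile}\label{sec:profile}
From now on $x=x_1$, and $v$, $\rho=1/v$, $P$, and $e$ denote the velocity,
density, pressure, and internal energy of the profile. Put
\[
 h=-v',\qquad a=\Gamma/\eps,\qquad \Theta=ae,\qquad
 \Sigma=1-v+P_-,\qquad K=P_+,\qquad N=1-\eps .
\]
Then $P=\eps\rho\Theta$, and the profile equations are
\[
 h=\Sigma-P,\qquad \nu\Theta'=\Theta-\Theta_*(v),\qquad
 \Theta_*(v)=\Theta_-+a\bigl(\tfrac12(1-v)^2+P_-(1-v)\bigr).
\]
By \cite{Gi}, $v$ decreases strictly from $1$ to $\eps$ and $\Theta$
increases. The jump conditions give
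\begin{equation}\label{eq:RH}
 K=\Theta_+=N+P_-,\qquad \gamma K=1+\tfrac12\Gamma N,\qquad
 1-\tfrac12aN=\gamma P_-/\eps=(\eps M^2)^{-1}.
\end{equation}
Thus $a\le2+O(\eps)$, $P_-<\eps$, and $K=1+O(\eps)$. We place the origin just
behind the layer, by requiring $v(0)=\eps+\eps^{n+1}$. Let $\mathfrak e$ solve
$\nu\mathfrak e'=\mathfrak e-e^{2x}/2$ with $\mathfrak e(0)=1/2$.

\begin{lemma}[Profile bounds]\label{lem:profile}
On $\R$ one has $P\ls\eps\rho$, $0\le\Theta_+-\Theta\ls v-\eps$,
$\Theta'\ls v-\eps$, and $|h'|\ls h/\eps$. Where $v\le1/2$ one has
$h\asymp(v-\eps)/v$. For $x\ge0$ one has
$v-\eps\ls\eps^{n+1}e^{-x/(3\eps)}$. For $x\le0$,
\begin{gather*}
 1-v+h+\Theta'\ls e^{5x/8},\qquad 0\le P-P_-\ls\eps\rho e^{5x/8},\qquad
 \int_x^0\rho\ls L+|x|,\\
 |1-v-e^x|+|\Theta-\Theta_--a\mathfrak e|\ls\eps Le^{5x/8}.
\end{gather*}
\end{lemma}
\begin{proof}
The bounds on $\Theta_+-\Theta$ and $\Theta'$ follow from
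$\Theta_*(v)\le\Theta\le\Theta_*(\eps)$. The identity
\[
 h=(v-\eps)(K-v)/v+\eps\rho(\Theta_+-\Theta)
\]
gives the size of $h$ for $v\le1/2$. This in turn gives the decay for $x\ge0$
and the bound on $\int\rho$, and shows that $v=1/2$ at a distance $O(1)$ from
the origin.

Put $y_1=1-v$ and $y_2=\Theta-\Theta_-$. Then $y_1'=y_1-(P-P_-)$ and
$0\le P-P_-\ls\eps\rho(y_1+y_2)$. Where $v\ge1/2$, the profile equations give
$(y_1+y_2/4)'\ge\frac58(y_1+y_2/4)$, which proves the upstream decay.
Integrating the equations for $y_1$ and $y_2$ backward from $0$ gives the last
estimate.

Finally, $h'=h-\rho Ph-\eps\rho\Theta'$ and $\nu\Theta''=\Theta'-a\Sigma h$.
On $[x,x+1]$ these give $h\ls h(x)$ and $\Theta'\ge\Theta'(x)-Ch(x)$.
Integrating $h'\le h-\eps\Theta'$ over this interval yields
$\eps\Theta'(x)\ls h(x)$. Hence $|h'|\ls h/\eps$.
\end{proof}

\section{The spectral problem}\label{sec:spectral}
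\subsection{The eigenvalue equations}
By rotation, take $\mathbf k=k\mathbf e_2$ with $k\ge0$. The velocity
components in the remaining transverse directions satisfy
$\lambda\rho f+f'=\mu(f''-k^2f)$, and multiplication by $\bar f$ shows that
they vanish. Let $(r,u,-iw,\theta)$ be the perturbation of
$(\rho,u_1,u_2,\Theta)$, and set
\[
 \dv=u'+kw,\quad \zeta=w'+ku,\quad q=\rho u+vr,\quad
 p=Pvr+\eps\rho\theta,\quad G=p-\dv .
\]
From now on $\bu=(u,w)$. The linearized equations are
\begin{align}
 \lambda r+q'+k\rho w&=0,\label{eq:mass}\\
 \lambda\rho u+u'-hq+G'+\mu k\zeta&=0,\qquad
 \lambda\rho w+w'-kG-\mu\zeta'=0,\label{eq:mom}\\
 \lambda\rho\theta+\theta'-\nu(\theta''-k^2\theta)
 &=-\Theta'q-a(\Sigma\dv-hG-3hkw).\label{eq:heat}
\end{align}
With $E=\Theta-\Theta_++\frac a2(v-\eps)^2=O(v-\eps)$, introduce the fluxes
\begin{gather*}
 F=G+u,\qquad \Pi=F+vq,\qquad T=w-\mu\zeta,\\
 H=\theta-\nu\theta'+a\Sigma u+Eq+a(v-\eps)F .
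\end{gather*}
They satisfy
\begin{equation}\label{eq:flux}
\begin{aligned}
 \Pi'&=-\lambda q-k(2w-T),\qquad T'=-\lambda\rho w+kG,\\
 H'&=-\lambda\bigl(\rho\theta+Er+a(v-\eps)\rho u\bigr)-\nu k^2\theta\\
 &\quad-k\bigl((\rho E+a\Sigma-3ah)w+a(v-\eps)(w-T)\bigr).
\end{aligned}
\end{equation}
Thus $Z=(q,\Pi,T,H,u,w,\theta)$ solves a system $Z'=\mathsf A(x)Z$ whose first
four rows vanish at $(\lambda,k)=0$. A \emph{mode} is a nonzero $L^2$ solution
with $\Rea\lambda\ge0$ and $(\lambda,k)\ne0$. By conjugation we may assume
$\Ima\lambda\ge0$.

\begin{lemma}[Behavior at infinity]\label{lem:split}
For $\Rea\lambda\ge0$ and $(\lambda,k)\ne0$, each matrix $\mathsf A(\pm\infty)$
has no imaginary eigenvalue and has three eigenvalues with positive real part.
Upstream, these real parts are at least $2/3-O(\eps^{1/2})$. In particular, a
mode decays exponentially, and it is $O(e^{5x/8})$ at $-\infty$.
\end{lemma}
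\begin{proof}
Consider a solution of a frozen system proportional to $e^{sx}$, and put
$\Omega=\lambda+vs$ and $z=s^2-k^2$. If $\zeta\ne0$, then $\mu z=\rho\Omega$,
so $\Rea s<0$ or $\Rea s\ge1/\mu$. If $\zeta=0$, the viscous force is $z\bu$.
With $\mathcal E=P|vr|^2+\rho|\bu|^2+\eps\rho^2|\theta|^2/(aP)$, the usual
energy identity reads
\[
 \mathcal E\Rea\Omega+2\Rea s\,\Rea(p\bar u)
 =\Rea z\,\bigl(|\bu|^2+\nu\eps\rho|\theta|^2/(aP)\bigr).
\]
If $\Rea s=0$ and $(s,k)\ne0$, it forces $\bu=0$ and $\theta=0$, and then
$r=0$. If $s=k=0$, then $\lambda\ne0$ and the solution is again trivial.
Upstream $|p|^2\ls\eps\mathcal E$, so $\Rea s>0$ implies
$\frac32\Rea s\ge1-O(\eps^{1/2})$. The number of growing exponents is constant
in $(\lambda,k)$. It equals three at $k=0$ and small $\lambda>0$, since the
flow is supersonic upstream and subsonic downstream.
\end{proof}

\subsection{Displacement variables}
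Put $D=\lambda+v\partial_x$. Let $\xi$ and $\eta$ be the solutions of
\[
 (D+h)\xi=u,\qquad D\eta=w
\]
that decay at $-\infty$, and set $U=D\xi=u-h\xi$ and $J=\xi'+k\eta$. The
function $-(\rho\xi)'-k\rho\eta$ solves \eqref{eq:mass} and decays upstream,
so it equals $r$. With $\pi=\eps\rho(\theta+\Theta'\xi)$, it follows that
\begin{equation}\label{eq:lagr}
\begin{gathered}
 q=\lambda\rho\xi-k\eta=\rho u-J-\rho h\xi,\qquad p=-PJ-P'\xi+\pi,\\
 \dv=DJ+h'\xi,\qquad (D+P)J=U-F+\pi .
\end{gathered}
\end{equation}
The momentum equations become
\begin{equation}\label{eq:sys}
\begin{aligned}
 u'&=u-F-kw+p,& F'&=-\lambda\rho U-kh\eta-k(w-T),\\
 \mu w'&=w-T-\mu ku,& T'&=-\lambda\rho w+k(F-u).
\end{aligned}
\end{equation}

\section{The pressureless problem}\label{sec:limit}
In this section $x<0$, $y=e^x$, $v_0=1-y$, and $\rho_0=1/v_0$. The
\emph{pressureless problem} is \eqref{eq:sys} with $p=0$ and with $(v,h)$
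replaced by $(v_0,y)$, also in the definitions of $\xi$ and $\eta$.
Equivalently,
\begin{equation}\label{eq:lim}
\begin{aligned}
 \lambda\rho_0u+u'-u''+\mu k^2u-\tfrac14kw'&=y(\lambda\rho_0\xi-k\eta),\\
 \lambda\rho_0w+w'-\mu w''+k^2w+\tfrac14ku'&=0 .
\end{aligned}
\end{equation}
Norms and inner products here are those of $L^2(e^{-x}dx)$. Thus
$\|f\|^2=\int_0^1|f/y|^2dy$ and $\|f'\|^2=\int_0^1|f_y|^2dy$. For $f$
vanishing at both ends, and for any $g$,
\begin{equation}\label{eq:hardy}
 \int_0^1\frac{|f|^2\,dy}{y(1-y)}\le\frac12\|f'\|^2,\qquad
 \int_0^1\Bigl|\frac1{1-y}\int_y^1g\Bigr|^2dy\le\int_0^1\frac{y|g|^2}{1-y}\,dy .
\end{equation}
The first inequality holds because $y(1-y)$ is a positive eigenfunction. The
second follows from Jensen's inequality and $-\log(1-y)\le y/(1-y)$. By
Fubini's theorem they give, for $u(0)=0$,
\begin{equation}\label{eq:eta}
 \int_{-\infty}^0|u(x)|\int_{-\infty}^x\rho_0|w|\,dx'\,dx
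 \le2^{-1/2}\|w\|\,\|u'\| .
\end{equation}

If $u(0)=w(0)=0$, the second equation of \eqref{eq:lim} gives
$\mu\|w'\|^2+k^2\|w\|^2\le\frac14k|\langle u',w\rangle|$. Since
$\langle u',w\rangle=\langle u,w-w'\rangle$ and $\|w-w'\|=\|w'\|$, we obtain
\begin{equation}\label{eq:west}
 k\|w\|\le\tfrac14\|u'\|,\qquad \|w'\|\le\tfrac13k\|u\| .
\end{equation}

\subsection{A rigid wall}
\begin{proposition}\label{prop:wall}
Let $\lambda=i\tau$ with $\tau\ge0$, and let $k\ge0$. A solution of the
pressureless problem with $|u|+|w|+|F|+|T|\ls e^{5x/8}$ and $u(0)=w(0)=0$ is
zero.
\end{proposition}
\begin{proof}
Put $I_0=\int\rho_0|u|^2e^{-x}dx$ and $I=\lambda\int\rho_0\xi\bar u\,dx$. The
first equation gives
\begin{equation}\label{eq:wall}
 \lambda I_0+\|u'\|^2+\mu k^2\|u\|^2
 =I+\tfrac14k\langle w',u\rangle-k\int\eta\bar u\,dx .
\end{equation}
We bound $I$ in two ways. Multiplying the equation for $\xi$ by
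$\rho_0\bar\xi$ gives $\int y\rho_0|\xi|^2\le\int\rho_0|u||\xi|$. By
Cauchy--Schwarz, $|I|\le\tau I_0$.

Next put $f=\rho_0u$ and $f_*=\int_{-\infty}^x|f'|$. Since
$D(\lambda\rho_0\xi-f)=-v_0f'$, we have $|\lambda\rho_0\xi|\le2f_*$. By
\eqref{eq:hardy}, $|I|\le2\int v_0f_*^2\,dx\le\|(v_0f_*)'\|^2$. An integration
by parts shows that this last quantity and $\|u'\|^2$ both equal
$\int v_0^2|f_y|^2dy$. Hence $|I|\le\|u'\|^2$.

Combining the two bounds gives
$\frac54|I|\le\frac34\tau I_0+\frac12\|u'\|^2$. Multiply \eqref{eq:wall} by
$1-\frac34i$, which has modulus $\frac54$, and take real parts. By
\eqref{eq:eta} and \eqref{eq:west},
\[
 \tfrac12\|u'\|^2+\tfrac34k^2\|u\|^2
 \le\tfrac54\Bigl(\tfrac1{12}k^2\|u\|^2+\tfrac1{4\sqrt2}\|u'\|^2\Bigr).
\]
Thus $u=0$, and $w=0$ by \eqref{eq:west}.
\end{proof}

\subsection{The static response}
Let $\alpha,\beta\ge0$ solve $\alpha^2+\alpha=k^2=\beta^2+\frac43\beta$, and put
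\[
 b_0=\beta+\tfrac43,\qquad \delta_1=\alpha-\beta,\qquad
 \delta_2=b_0-\alpha-1=\tfrac13-\delta_1,\qquad \Delta=1+\delta_1 .
\]
Then $\beta\asymp k\varrho$, and
$\delta_1=\beta/(3(\alpha+\beta+1))$ satisfies $\delta_1\le\frac16$ and
$\delta_1\asymp\varrho^2$. For $Y=(mu,mw,F,T)$ define
\[
 [Y]=\int_{-\infty}^0e^{-x/2}|Y|\,dx,\qquad
 \N(Y)=\sup_{x\le0}e^{-x/2}|Y|+m[Y].
\]
Write the pressureless problem at $\lambda=0$ as $Y'=\mathcal AY+\mathcal BY$.
Here $\mathcal A$ is a constant matrix, and $\mathcal BY$ is the term
$-ky\eta_0$ in $F'$, with $\eta_0=\int_{-\infty}^x\rho_0w$.

\begin{lemma}\label{lem:static}
Uniformly in $k\ge0$, every $Y$ with $\N(Y)<\infty$ satisfies
\[
 \N(Y)\ls m|\bu(0)|+
 \min\bigl\{[Y'-\mathcal AY],\,[Y'-\mathcal AY-\mathcal BY]\bigr\}.
\]
The static problem has a unique solution with $\N(Y)<\infty$ and prescribed
$\bu(0)$. If $w^0$ belongs to the solution of $Y'=\mathcal AY$ with the same
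data, then $\|w-w^0\|\le\|w\|/(4\sqrt2)$.
\end{lemma}
\begin{proof}
The eigenvalues of $\mathcal A$ are $\alpha+1$, $b_0$, $-\alpha$, and $-\beta$.
The matrices $(\mathcal A-\frac12)/m$ therefore form a compact hyperbolic
family for $0\le k\le\infty$. The growing solutions have
$\bu=(\alpha+1,-k)e^{(\alpha+1)x}$ and $\bu=(-k,b_0)e^{b_0x}$, so they are
determined by $\bu(0)$. The same holds for the rescaled system at $k=\infty$,
where growing solutions satisfy $F=T=-\frac67m(u+w)$. The Green function of
the Dirichlet problem, conjugated by $e^{-x/2}$, is thus
$O(e^{-cm|x-x'|})$. This proves the first bound.

Given $w$, let $Y^1$ solve $(Y^1)'=\mathcal AY^1+\mathcal BY$ with zero
Dirichlet data. The identity \eqref{eq:wall} at $\lambda=0$, with
\eqref{eq:eta} and \eqref{eq:west}, gives $\|(u^1)'\|\le k\|w\|/\sqrt2$. Hence
$\|w^1\|\le\|w\|/(4\sqrt2)$, and the map $w\mapsto w^1$ is a contraction. Since
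$[\mathcal BY]\ls k\|w\|$ and $m\|w\|\ls\N(Y)$, the remaining statements
follow.
\end{proof}

For $k>0$ we may thus define real numbers $S_1,S_2,B_1,B_2$ by
\[
 F(0)=-S_1u(0)-B_1w(0),\qquad T(0)=-S_2u(0)-B_2w(0).
\]

\begin{proposition}[Signs of the response]\label{prop:signs}
Uniformly in $k>0$,
\[
 S_2\asymp k,\qquad k-S_2\asymp k\varrho^2,\qquad |S_1|\ls k\varrho,\qquad
 B_1\asymp k,\qquad B_2\asymp k\varrho .
\]
Each of the four coefficients, divided by $k$, tends to $6/7$ as $k\to\infty$.
Moreover, if $\Rea X\ge X_0:=\mu(b_0+k)$, then
\begin{equation}\label{eq:nostatic}
 \Bigl|S_1+S_2-\frac{(B_1+B_2)S_2}{X+B_2}\Bigr|\gtrsim k .
\end{equation}
\end{proposition}
\begin{proof}
Write $\bu(0)=(u_0,w_0)$. Differentiation gives
\begin{align*}
 \bigl(e^{\alpha x}(\alpha F-kT-\alpha u)\bigr)'&=-\alpha ke^{\alpha x}y\eta_0,\\
 \bigl(e^{\beta x}(kF-\beta T+\beta w)\bigr)'&=-k^2e^{\beta x}y\eta_0 .
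\end{align*}
Let $\varpi_c(y)$ be the mean of $t^c$ over $y<t<1$, and put
$I_1=k\int w\varpi_\beta\,dx$ and
$I_2=k\int w(\varpi_\beta-\varpi_\alpha)\,dx$. Integrating the two identities
and solving for the fluxes, we find
\begin{equation}\label{eq:resp}
 -T(0)=\frac{k(u_0+I_2)+\beta w_0}{\Delta},\qquad
 -F(0)=I_1+\frac\beta k\bigl(w_0-T(0)\bigr).
\end{equation}
We have $0\le t^\beta-t^\alpha\le\delta_1t^\beta\log(1/t)$ and
\[
 \int_0^1\frac{t^{2\beta+1}\log^2t}{1-t}\,dt
 =2\sum_{j\ge0}(2\beta+2+j)^{-3}\le(2\beta+\tfrac32)^{-2}.
\]
Thus \eqref{eq:hardy} and $k\le\beta+\frac23$ give
\[
 |I_1|\le k\|w\|,\qquad
 |I_2|\le\frac{\delta_1k\|w\|}{2\beta+3/2}\le\frac{\delta_1}2\|w\| .
\]

Let $R=2\alpha+1\ge\max\{1,2k\}$ and $g=e^{(\alpha+1)x}-e^{b_0x}$. Then
$w^0=u_0w_a+w_0w_b$, where
\[
 w_a=-\frac{kb_0\,g}{(\alpha+1)(1+\delta_2)},\qquad
 w_b=e^{b_0x}-\frac{\alpha g}{1+\delta_2}.
\]
Since
$\|g\|^2=2\delta_2^2/(R(R+\delta_2)(R+2\delta_2))
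=2\delta_2\langle g,e^{b_0x}\rangle/R$, we obtain
\[
 \|w_a\|,\ \|w_b-e^{b_0x}\|\le\frac{\sqrt2\,k}{3R^{3/2}}<0.236,\qquad
 \|w_b\|\le\|e^{b_0x}\|\le\min\{0.775,(2k)^{-1/2}\}.
\]

For the data $(1,0)$, Lemma~\ref{lem:static} gives $\|w\|<0.3$ and
$\|w\|\ls\varrho$. Now $S_2=k(1+I_2)/\Delta$ and $S_1=I_1+\beta S_2/k$, which
gives the bounds on $S_1$ and $S_2$.

For the data $(0,1)$ we have $\|w\|<0.95$ and $\|w-e^{b_0x}\|<0.41$. Since
$k^2=\beta b_0$, it follows that $k|I_2|\le\beta/6$, and
$B_2=(\beta+kI_2)/\Delta\asymp\beta$. Also
\[
 \Delta B_1=\frac{k(\alpha+1)}{b_0}
 +k\int w\bigl((\alpha+1)\varpi_\beta-\beta\varpi_\alpha\bigr)\,dx .
\]
The first term is at least $3k/4$, and the factor multiplying $w$ lies in
$[0,\Delta]$. Hence $\Delta B_1\ge(0.75-0.48)k$. As $k\to\infty$ we have
$\|w\|\to0$ for both data, $\beta/k\to1$, and $\Delta\to7/6$. This gives the
limits.

For \eqref{eq:nostatic}, take $u_0=1$ and $w_0=-S_2/(X+B_2)$. Then
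$T(0)=Xw_0$, and the expression inside the absolute value is $-F(0)-T(0)$. Call
it $k\epsilon_*$. With $\Lambda(X)=(\beta+k)X-\beta$, \eqref{eq:resp} gives
\[
 w_0=\frac{k(I_1-k\epsilon_*)}{\Lambda(X)},\qquad
 1+I_2=-\frac{\Delta X+\beta}{\Lambda(X)}(I_1-k\epsilon_*).
\]
Both quotients have largest modulus at $X=X_0=1+\mu(\beta+k)$, where
$\Lambda=k+\mu(\beta+k)^2$. There
\[
 \frac{k(\Delta X_0+\beta)}{\Lambda}\le\Delta+\frac{k\beta}\Lambda
 \le\frac32,\qquad \frac{k^2}{\Lambda\sqrt{2k}}\le\frac1{\sqrt6}.
\]
Therefore $1\le\frac{19}{12}(\|w\|+|\epsilon_*|)$, and
\[
 \|w\|\le0.177\|w\|+\bigl(\tfrac{19}{12}\cdot0.236+0.409\bigr)
 (\|w\|+|\epsilon_*|).
\]
The total coefficient of $\|w\|$ on the right is less than $0.96$. Thus
$\|w\|\ls|\epsilon_*|$, and so $|\epsilon_*|\gtrsim1$.
\end{proof}

\section{Exclusion of high frequencies}\label{sec:high}
In this section $\|\cdot\|$ is the norm of $L^2(\R,W\,dx)$, where
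$W=\max\{1,e^{-x/2}\}$. Put $\chi=\min\{1,(v-\eps)/\eps\}^{1/2}$, so that
$h+\Theta'\ls\chi^2$.

Multiplying a transport equation $(D+c)f=g$ by $\omega\bar f$, for a weight
$\omega$, produces the damping coefficient $c+h/2-v\omega'/(2\omega)$. By
Lemma~\ref{lem:profile} this is bounded below when $c\ge0$ and
$\omega=W\chi^2$, and also when $c=P$ and $\omega=W$. Hence
\begin{equation}\label{eq:tr}
\begin{gathered}
 \|\chi\eta\|\ls\|w\|,\qquad \|\chi\xi\|\ls\|u\|,\qquad
 \|\chi\sqrt\rho\,\xi\|\ls\|\sqrt\rho\,u\|,\\
 \|J\|+\|DJ\|\ls\|u\|+\|F\|+\|\theta\| .
\end{gathered}
\end{equation}
The last bracket in \eqref{eq:heat} equals $(\Sigma u)'-hF+(\Sigma-3h)kw$, and
$\|\Theta'q\|\ls\|u\|+\|J\|$. When $|\lambda|+k^2$ is large, multiplying
\eqref{eq:heat} by $W\bar\theta$ therefore gives
\begin{equation}\label{eq:thhigh}
 \|\theta\|\ls(|\lambda|+k^2)^{-1/2}\|\bu\|+(|\lambda|+k^2)^{-1}\|F\| .
\end{equation}

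\begin{proposition}\label{prop:high1}
There is no sequence of modes with $|\lambda|/(1+\eps^{1/2}k)\to\infty$.
\end{proposition}
\begin{proof}
Normalize $|\lambda|\,\|\sqrt\rho\,\bu\|^2+\|G\|^2+\|\zeta\|^2=1$. By
\eqref{eq:tr} and \eqref{eq:thhigh}, $\|F\|+\|J\|\ls1$ and $\|\pi\|\to0$.
Multiplying \eqref{eq:mom} by $W\bar\bu$ gives
\[
 \int W\bigl(\lambda\rho|\bu|^2+|G|^2+\mu|\zeta|^2\bigr)
 =\int W\bigl(G\bar p+hq\bar u-\bu'\cdot\bar\bu\bigr)
 +\int W'(G\bar u-\mu\zeta\bar w).
\]
The real part of $\int W\bu'\cdot\bar\bu$ is $O(\|\bu\|^2)$, and its imaginary
part is that of $\int W((p-G)\bar u+\zeta\bar w)$. Using the second formula for
$q$ in \eqref{eq:lagr}, we obtain
\begin{equation}\label{eq:high}
 1\ls o(1)+\int W\bigl(|PJ|+P'|\xi|\bigr)\bigl(|F|+|u|\bigr).
\end{equation}
We show that the right side tends to zero.

The function $J_*=\lambda J+F$ satisfies
\[
 (D+P)J_*=PF+\lambda\pi-kv(h\eta+\mu\zeta).
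\]
Multiply by $\eps\rho W\bar J_*$. The damping is at least $cW\omega$, where
$\omega=\eps(1+\rho P)$, and $P\ls\eps\rho\ls\sqrt\omega$. Hence
$\|PJ_*\|\ls1+|\lambda|\,\|\pi\|+\eps^{1/2}k$, and so $\|PJ\|\to0$. Since
$P'\ls\rho\chi$, \eqref{eq:tr} also gives $\int WP'|\xi||u|\to0$.

It remains to bound $\Psi\sup W^{1/2}|F|$, where $\Psi=\int W^{1/2}P'|\xi|$.
Put $l=(\eps/|\lambda|)^{1/2}$. By \eqref{eq:sys}, $\|F'\|\ls k+1/l$, so
$\sup W^{1/2}|F|\ls(k+1/l)^{1/2}$.

The functions $(\partial_x\pm k)(W^{1/2}(u\pm w))$ equal $-W^{1/2}P'\xi$ plus
terms bounded in $L^2$. Invert these operators. We find that $W^{1/2}u$ is the
sum of a function bounded by $\Psi$ and a function whose derivative is bounded
in $L^2$, and that $k\|w\|\ls1+k^{1/2}\Psi$. Since $\|u\|_{L^2(0,\infty)}\ls l$,
averaging over $(0,l)$ gives
\[
 W^{1/2}|u(x)|\ls\Psi+l^{1/2}+|x|^{1/2}.
\]
Now multiply $\lambda\xi=u-h\xi-vJ+kv\eta$ by $W^{1/2}P'$ and integrate
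absolute values. Lemma~\ref{lem:profile} gives
$\int P'|x|^{1/2}\ls(\eps L)^{1/2}$ and $\int(vP'/\chi)^2\ls\eps$. Thus
\[
 |\lambda|\Psi\ls\Psi+l^{1/2}+(\eps L)^{1/2}+(\eps k)^{1/2}\Psi .
\]
The terms in $\Psi$ on the right can be absorbed. Therefore
\[
 \Psi\,(k+1/l)^{1/2}\ls|\lambda|^{-1}
 \bigl(1+kl+\eps L/l+\eps Lk\bigr)^{1/2}\to0,
\]
because $\eps^{1/2}k\le|\lambda|$. This contradicts \eqref{eq:high}.
\end{proof}

\begin{proposition}\label{prop:high2}
There is no sequence of modes with $k\ge\eps^{-9/10}$ and
$|\lambda|\ls\eps^{1/2}k$.
\end{proposition}
\begin{proof}
By \eqref{eq:sys} and \eqref{eq:tr},
$\|(\partial_x\mp k)(F\pm T)\|\ls(|\lambda|/\eps+k)\|\bu\|$. Together with
\eqref{eq:thhigh} and \eqref{eq:tr}, this gives
\[
 \|F\|+\|T\|+\|\zeta\|+\|DJ\|+\|\theta\|\ls\eps^{-1/2}\|\bu\| .
\]
Put $\Psi=(\int h|\xi|^2dx)^{1/2}$. We have $k\|\bu\|\ls\|\dv\|+\|\zeta\|$ and
$\dv=DJ+h'\xi$. Since $|h'|\ls h/\eps$ and $hW\ls1$, it follows that
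$\|\bu\|\ls\Psi/(\eps k)$.

Since $u''-k^2u=\dv'-k\zeta$, we may write $u=u_1+u_2$, where
\[
 u_1''-k^2u_1=(h'\xi)',\qquad \|u_2\|\ls k^{-1}\eps^{-1/2}\|\bu\| .
\]
Split $\xi=\xi_1+\xi_2$ with $(D+h)\xi_j=u_j$. Then $U_1=D\xi_1$ satisfies
\[
 U_1''-k^2U_1+(h\xi_1')'-k^2h\xi_1=(h'\xi_2)'.
\]
Multiply by $\bar\xi_1$ and integrate. The terms containing $\Rea\lambda$ and
the boundary terms at $+\infty$ have a favorable sign, so
\[
 \Rea\int U_1'\bar\xi_1'\ge-\frac12\int h|\xi_1'|^2,\qquad
 \Rea\int U_1\bar\xi_1\ge\frac12\int h|\xi_1|^2 .
\]
Hence
\[
 \frac12\int h|\xi_1'|^2+\frac32k^2\int h|\xi_1|^2
 \le\int|h'||\xi_2||\xi_1'| .
\]
By $|h'|\ls h/\eps$ and \eqref{eq:tr}, we obtain
$\Psi\ls(1+(\eps k)^{-1})\|u_2\|\ls\eps^{1/5}\Psi$. Thus $\Psi=0$, and the
mode is trivial.
\end{proof}

\section{Matching across the layer}\label{sec:match}
In Sections~\ref{sec:match}--\ref{sec:glance} we consider modes with
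\begin{equation}\label{eq:range}
 \lambda=i\tau,\qquad 0\le\tau\ls1+\eps^{1/2}k,\qquad k\le\eps^{-9/10}.
\end{equation}
We put $\kappa=\min\{1,k+\tau\}$.

\subsection{Upstream bounds}
The normal velocity jumps across the thin layer in which the pressure rises.
The variable $\tilde u=u+(P-P_-)\xi$ removes this jump. By \eqref{eq:lagr} and
\eqref{eq:sys},
\begin{equation}\label{eq:tilde}
\begin{gathered}
 (D+1-v)\xi=\tilde u,\qquad \tilde u'=\tilde u-F-kw+e_1,\\
 e_1=(P-P_-)(J-k\eta-\xi)-PJ+\pi .
\end{gathered}
\end{equation}
From now on $Y=(m\tilde u,mw,F,T)$ and $\N=\N(Y)$. We also write
$\N_\theta=\N(m\theta)$, $\N_+=\N+\N_\theta$, and
\[
 \psi=\xi(0),\qquad \tilde u_0=\tilde u(0),\qquad w_0=w(0).
\]

If $(D+c)f=g$ with $c\ge0$, then $f_1=e^{-x/2}|f|$ satisfies
\[
 (vf_1)'+(c+h+v/2)f_1\le e^{-x/2}|g| .
\]
Consequently $[(c+h+v/2)f]\le[g]$ and $\sup f_1\ls L\sup e^{-x/2}|g|$. The
factor $L$ is absent when $c=1-v$. This gives
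\begin{equation}\label{eq:up}
\begin{gathered}
 \N(m\xi)+\N(mu)\ls\N,\qquad
 \sup_{x\le0}e^{-x/2}(m|\eta|+|J|)\ls L\N_+,\\
 [J]+m[(h+v)\eta]\ls\N_+/m,\qquad [e_1]\ls\eps L^2\N_+ .
\end{gathered}
\end{equation}
At $x=0$ we therefore have
\begin{equation}\label{eq:zero}
\begin{gathered}
 \tilde u_0=(1+\lambda)\psi+O(\eps L\N_+),\qquad u-\eps q=O(\eps L\N_+),\\
 \eps q=\lambda\psi(1+O(\eps^n))-\eps k\eta .
\end{gathered}
\end{equation}
Integrating the flux equations from $-\infty$ gives, for $x\le0$,
\begin{equation}\label{eq:fluxbd}
 |F|+|T|+|H|\ls(k+\tau L)e^{x/2}\N_+/m .
\end{equation}

\subsection{The downstream conditions}
For a number $s$ put $\Omega=\lambda+\eps s$, $z=s^2-k^2$, and
$\varphi=\eps z/\Omega$. Define linear functions of $Z$ by
\[
 \ell(s)=s(\Pi-\eps q)+kT-\Omega q-z(u-\eps q),\qquad
 \fh(s)=H-aK\eps q-\nu s\theta .
\]
On solutions of the frozen system $Z'=\mathsf A(+\infty)Z$, differentiation
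gives
\begin{align*}
 \ell'-s\ell&=\bigl(\Omega^2-\eps z(\Omega+K)\bigr)r-z\theta,\\
 \fh'-s\fh&=\Gamma K\Omega r-(\Omega/\eps-\nu z)\theta .
\end{align*}
The irrotational exponents are the roots of
\begin{equation}\label{eq:disp}
 \bigl(\Omega-\varphi(\Omega+K)\bigr)(1-\nu\varphi)=\Gamma K\varphi ,
\end{equation}
and for such a root $(1-\nu\varphi)\ell-\varphi\fh$ is a left eigenvector. The
growing vortical exponent $b$ solves $\mu(b^2-k^2)=\Omega_b/\eps$, where
$\Omega_b=\lambda+\eps b$. Its left eigenvector is
\[
 \fl_b=k(\Pi-\eps q)+bT-\Omega_bw/\eps .
\]
Explicit solution of the quadratic gives $\Rea b\ge b_0$,
$0\le\arg b\le\pi/4$, $|b|\asymp m+(\tau/\eps)^{1/2}$, and
$|\Omega_b|\asymp\tau+\eps m$.

\begin{lemma}[Acoustic and thermal exponents]\label{lem:roots}
The two roots of \eqref{eq:disp} with positive real part can be labeled $s$ and
$s_2$ so that
\begin{gather*}
 \varphi=\frac{\Omega(1+O(\eps))}{K+\Omega},\qquad
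 \Bigl|\frac{\varphi}{1-\nu\varphi}\Bigr|\ls|\Omega|,\qquad
 |\Omega|\asymp\tau+\eps k,\qquad |s|\ls k+\eps^{-1/2}\tau,\\
 \nu\varphi_2=1+O(\eps),\qquad \Rea s_2\ge1/\nu-o(1),\qquad
 m\ls\Rea s_2\le|s_2|\ls|b| .
\end{gather*}
If $\Omega\to0$, then $\Omega/\varphi=\gamma K+\Omega+O(\eps|\Omega|)$.
\end{lemma}
\begin{proof}
For a growing root $\Rea\Omega>0$, so \eqref{eq:disp} gives $|\varphi|\ls1$.
Hence the root is $O(|b|)$, $\Rea\Omega=o(1)$, and $|\Omega|\ls\eps^{-2/5}$. The
numbers $\Omega/(K+\Omega)$ and $1/\nu$ are then at least $c/(1+|\Omega|)$
apart. By \eqref{eq:disp}, $\varphi$ lies within $O(\eps|\varphi|)$ of exactly
one of them. The number of roots of each kind is constant on the connected set
\eqref{eq:range} with the origin removed. For $\tau=0$ and small $k$ there is
one of each, near $k$ and near $1/\nu$.

For the first root, $|z|\ls|\Omega|^2/\eps$. Either
$|s|+k\ls\eps^{-1/2}|\Omega|$, or $\Rea s\asymp|s|\asymp k$. In both cases
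$|\Omega|\asymp\tau+\eps k$. The bounds on $s_2$ follow from the real part of
$\nu(1+O(\eps))(s_2^2-k^2)=s_2+i\tau/\eps$. The last assertion is
\eqref{eq:disp} in the form $\Omega/\varphi=K+\Omega+\Gamma K/(1-\nu\varphi)$.
\end{proof}

From now on $s$, $\Omega$, $z$, and $\varphi$ refer to the acoustic root. We
normalize the two left eigenvectors as
\[
 \fl_1=\ell(s)-\frac{\varphi}{1-\nu\varphi}\fh(s),\qquad
 \fl_2=\fh(s_2)+O(\eps)\ell(s_2).
\]

\begin{lemma}[The tail of the profile]\label{lem:tail}
Let $Z'=\mathsf AZ+f$ on $x\ge0$, with $Z$ decaying. Suppose that
$|f|\le\eps^{n-C}f_0e^{-x/(3\eps)}$, with an additional factor $\kappa$ in the
first four components. Then at $x=0$
\[
 \kappa^{-2}|\fl_1|+|\fl_2|\ls\eps^{n-C}(|Z(0)|+f_0).
\]
If $f=0$, then also $|\fl_b|\ls\eps^{n-C}\kappa|Z(0)|$.
\end{lemma}
\begin{proof}
Use the norm $|g|_*=\sup_{x\ge0}e^{-x/(6\eps)}|g|$, in which integration from
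$0$ has norm $O(\eps)$. The variable $vr$ solves the damped equation
$(D+P)(vr)=G-\rho hu-\eps\rho\theta$. Put $Z_1=(u,w,\theta)$ and
$Z_2=(F,T,H)$. Up to terms of size $\eps^{-C}(|Z(0)|+f_0)$,
\[
 |vr|_*\ls|Z_1|_*+|Z_2|_*,\quad
 |Z_1|_*\ls\eps(m|Z_1|_*+|Z_2|_*),\quad
 |Z_2|_*\ls(\tau+\eps m^2)|Z_1|_*+\eps m|Z_2|_* .
\]
Since $\eps\tau+\eps m\to0$, we get $|Z|_*\ls\eps^{-C}(|Z(0)|+f_0)$.

The matrix $\mathsf A-\mathsf A(+\infty)$ is $O(\eps^{n-C}e^{-x/(3\eps)})$. Its
first four rows carry a factor $\kappa$, and its sixth row vanishes. The
coefficients of $\fl_1$ are $O(\eps^{-C}\kappa)$ on the four fluxes and
$O(\eps^{-C}\kappa^2)$ on $Z_1$. Now integrate $(e^{-sx}\fl_1)'$ over
$(0,\infty)$, and do the same for the other two eigenvectors.
\end{proof}

\begin{lemma}[The temperature]\label{lem:temp}
One has $\N_\theta\ls\N$.
\end{lemma}
\begin{proof}
Let $g$ be the right side of \eqref{eq:heat}. By \eqref{eq:up} and
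$\Theta'\ls v$, we have $[g]\ls\N+o(\N_\theta)$. The relation for $\fl_2$, the
definition of $H$, and \eqref{eq:zero} give the boundary condition
\[
 \nu\theta'(0)+(\nu s_2-1)\theta(0)=g_0,\qquad |g_0|\ls\N+o(\N_\theta).
\]
By Kato's inequality, $f=e^{-x/2}|\theta|$ satisfies
\[
 -\nu f''+(1-\nu)f'+\bigl(\nu k^2+\tfrac14(2-\nu)\bigr)f\le e^{-x/2}|g| .
\]
Integration over $x<0$ yields
$\nu(\Rea s_2-\frac12)f(0)+cm^2\int f\le[g]+|g_0|$. The coefficient of $f(0)$
is at least $cm$. Comparison with the Dirichlet Green function then gives
$m\sup f\ls[g]+|g_0|$. Hence $\N_\theta\ls\N+o(\N_\theta)$.
\end{proof}

Thus $\N_+$ may be replaced by $\N$ above, and $\N>0$. Define $V$ and $w_*$ by
\begin{equation}\label{eq:down}
 \Omega V/\eps=sF(0)+kT(0),\qquad \Omega_bw_*/\eps=kF(0)+bT(0).
\end{equation}
The relations for $\fl_1$ and $\fl_b$ state that, at $x=0$,
\begin{equation}\label{eq:V}
 V=\eps q+\varphi(u-\eps q)+O(\eps|\fh(s)|+\eps^3\kappa\N),\qquad
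 w_*=w_0+O(\eps^3\kappa\N).
\end{equation}
In particular, by \eqref{eq:zero} and \eqref{eq:fluxbd},
\begin{equation}\label{eq:V2}
 |V-\lambda\psi|\ls\eps L\bigl((k+\tau+|s|)/m+\min\{1,|\Omega|\}\bigr)\N .
\end{equation}

\subsection{Comparison with the pressureless problem}
By \eqref{eq:sys}, \eqref{eq:tilde}, and \eqref{eq:up}, the residual
$Y'-\mathcal AY$ consists of $-\lambda\rho U-kh\eta$, of $-\lambda\rho w$, and
of terms whose norm $[\,\cdot\,]$ is $O(\eps mL^2\N)$. Lemma~\ref{lem:static}
gives
\begin{equation}\label{eq:apriori}
 \N\ls m(|\tilde u_0|+|w_0|)+\bigl[\tau\rho(|U|+|w|)+kh|\eta|\bigr].
\end{equation}

\begin{lemma}\label{lem:compare}
Suppose $\tau\ls\eps^{1/2}k$, and put $\delta_0=L^C(\eps^{1/2}\varrho+\eps m)$.
Then $\N\ls m(|\tilde u_0|+|w_0|)$, and
\[
 |\Pi(0)+S_1\tilde u_0+B_1w_0|+|T(0)+S_2\tilde u_0+B_2w_0|\ls\delta_0\varrho\N .
\]
If also $k\le1$, then with $\iota=\tau+k^2$, for $x\le0$,
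\begin{equation}\label{eq:smallk}
\begin{gathered}
 |w|+|T|+|\eta|/L\ls ke^{x/2}\N,\qquad |F|+|H|\ls L\iota e^{x/2}\N,\\
 |\theta(0)|\ls L(\iota+\eps)\N .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
We have $[\tau\rho(|U|+|w|)]\ls\tau L\N/m$, and
$k[(h-y)\eta]\ls\eps L^2\N$ by Lemma~\ref{lem:profile}. Also
\[
 \eta(x)=\int_{-\infty}^x\exp\Bigl(-\lambda\int_{x'}^x\rho\Bigr)\rho w\,dx' .
\]
Use Fubini's theorem with $v_0\rho\ls L$ and $v_0|\rho-\rho_0|\ls\eps L\rho$.
This gives
\[
 k[y(\eta-\eta_0)]\ls k\int_{-\infty}^0
 \bigl(\tau L(L+|x|)+\eps L\rho\bigr)|w|\,dx\ls\delta_0\N .
\]
Thus $[Y'-\mathcal AY-\mathcal BY]\ls\delta_0\N$. Let $Y^*$ be the static
solution with data $(\tilde u_0,w_0)$. Lemma~\ref{lem:static} gives
$\N(Y-Y^*)\ls\delta_0\N$ and the bound on $\N$. Since
$\Pi(0)-F(0)=O(\delta_0\N)$, this proves the lemma for $k\ge1$.

Let $k\le1$. The bound on $T$ is \eqref{eq:fluxbd}, and \eqref{eq:down} gives
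$|w_0|\ls k\N$. Integrating the equation for $w$ backward gives the bounds on
$w$ and $\eta$. The flux equations then give those on $F$ and $H$, and the
relation for $\fl_2$ gives that on $\theta(0)$.

The static solution also satisfies the first line of \eqref{eq:flux}, with
$\lambda=0$ and $\Pi^*(0)=F^*(0)$. Subtract and integrate. The terms
containing $k$ are $O(k\delta_0\N)$, and
$\tau\int(|q|+\rho|w|)\ls\tau Lk\N$. This gives the additional factor $k$.
\end{proof}

\section{Exclusion of imaginary frequencies}\label{sec:imag}
\subsection{Frequencies above the surface wave}
\begin{proposition}\label{prop:fast}
There is no sequence of modes satisfying \eqref{eq:range} and
$\eps^{1/2}k/\tau\to0$.
\end{proposition}
\begin{proof}
Here $\tau\ls1$ and $\eps^{1/2}k\to0$. Also $|\Omega|\asymp\tau$,
$k+|s|\ls\eps^{-1/2}\tau$, and $|\Omega_b|\asymp\eps|b|^2$. Normalize $\N=1$.
By \eqref{eq:fluxbd} and \eqref{eq:down}--\eqref{eq:V2},
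\[
 m|\psi|\ls\eps^{1/2}k/\tau+\eps^{1/2}L+\eps mL,\qquad
 \tau|\psi|\ls\eps^{1/2}L,\qquad m|w_0|\ls(k+\tau L)/|b| .
\]
Since $|b|\gtrsim(\tau/\eps)^{1/2}$, it follows that
\begin{equation}\label{eq:data}
 (m+\tau L)(|\tilde u_0|+|w_0|)\to0 .
\end{equation}

Fix a small $t>0$. On $[-t,0]$ we have
\[
 |\tilde u|+|w|\ls|\tilde u_0|+|w_0|+|x|+\eps L^2,\qquad
 |\xi'|+k|\eta|\ls1+\int_{-1}^x\rho .
\]
The identity $(\lambda+1-v)U=\lambda\tilde u+(1-v)v\xi'$ gives
$\rho|U|\ls\rho|\tilde u|+|\xi'|$ there. Since $|x|\ls v+\eps L$, this interval
contributes $O(t\log(1/t))+o(1)$ to the last term of \eqref{eq:apriori}. For
$t$ small enough, the transport bounds on $x\le-t$ therefore give
\begin{equation}\label{eq:nontriv}
 1\ls m\int_{-\infty}^{-t}e^{-x/2}(|\tilde u|+|w|)\,dx\ls1/m .
\end{equation}
Thus $k$ is bounded, and we may assume that $k$ and $\tau$ converge.

By Lemmas~\ref{lem:profile} and~\ref{lem:split}, the system has an exponential
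dichotomy on $x\le-1$ that separates rates above $5/8$ from rates below $1/2$,
with uniform constants. So $|Z|\ls e^{5x/8}$ there. The modes converge, locally
uniformly on $x<0$, to a solution of the pressureless problem. The limit is
nonzero by \eqref{eq:nontriv}, and it has $\bu(0)=0$ by \eqref{eq:data}. This
contradicts Proposition~\ref{prop:wall}.
\end{proof}

\subsection{Short waves}
\begin{proposition}\label{prop:short}
There is no sequence of modes satisfying \eqref{eq:range} and
$\eps^{1/2}k\gtrsim1$.
\end{proposition}
\begin{proof}
Here $\tau\ls\eps^{1/2}k$ and $|s|+|b|\ls k$. Normalize $\N=1$. By
Lemma~\ref{lem:compare} and Proposition~\ref{prop:signs},
\[
 (k\tilde u_0,kw_0)\to(\hat u,\hat w)\ne0,\qquad
 F(0),\,T(0)\to\Phi:=-\tfrac67(\hat u+\hat w).
\]
Moreover $k(1+\lambda)\psi\to\hat u$ and $k(V-\lambda\psi)\to0$. The quantity
$\Omega/(\eps k^2)$ is bounded. Let $\omega$ be its limit.

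Suppose $\omega=0$. Then $|s-k|+|b-k|\ls|\Omega|/(\eps k)=o(k)$ and
$\Omega_b/\Omega\to1$. The first relation in \eqref{eq:down} gives $\Phi=0$, so
$\hat w=-\hat u$. The difference of the two relations gives
$k(V-w_0)\to0$. Hence $k\lambda\psi\to-\hat u$ and $k\psi\to2\hat u$. Since
$\lambda$ is imaginary, $\hat u=0$, a contradiction.

Suppose $\omega\ne0$. Then $\eps k^2$ is bounded, and $\lambda$ tends to a
nonzero multiple $\lambda_0$ of $\omega$, with $\Ima\lambda_0>0$. Let $\sigma$
and $\hat b$ be the limits of $s/k$ and $b/k$. Since
$\sigma^2=1+\omega\lambda_0/(1+\lambda_0)$ has positive imaginary part,
$\sigma$ lies in the first quadrant. The relations \eqref{eq:down} become
\[
 \omega\hat u=(1+1/\lambda_0)(1+\sigma)\Phi,\qquad
 \omega\hat w=(1+\hat b)\Phi .
\]
Thus $\Phi\ne0$, and
$\frac76\omega+(1+1/\lambda_0)(1+\sigma)+1+\hat b=0$. The real part of the left
side is at least two, a contradiction.
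\end{proof}

\subsection{The surface wave}
The remaining range is
\begin{equation}\label{eq:surf}
 \tau\ls\eps^{1/2}k\to0 .
\end{equation}
Here $|s|\ls k$ and $|\Omega|\ls\eps^{1/2}k$. Put
\[
 \delta=\delta_0+\eps^{1/2}k,\qquad X=\mu(b+k),\qquad \sigma=s/k,\qquad
 \hat\Omega=\Omega/(\eps^{1/2}k).
\]

\begin{lemma}[Dispersion relation]\label{lem:relation}
Under \eqref{eq:surf}, $\N\asymp m|\psi|$, $\sigma^2=1+\hat\Omega^2+O(\delta)$,
and
\begin{equation}\label{eq:star}
 \hat\Omega^2+\frac{\sigma S_1+S_2}k=Q+O(\delta),\qquad
 Q=\frac{(\sigma B_1+B_2)S_2}{k(X+B_2)} .
\end{equation}
\end{lemma}
\begin{proof}
The formula for $\sigma^2$ follows from Lemma~\ref{lem:roots}. Subtracting the
relations \eqref{eq:down} gives
\[
 \Omega_bw_*-\Omega V=\eps(b-k)T(0)-\eps(s-k)F(0).
\]
We have $\eps(b-k)=\Omega_b/X$, $\eps|s-k|\ls|\Omega|^2/k$, and
$|\Omega|\ls|\Omega_b|$. Hence $w_0=T(0)/X+O(\delta\N/m)$. Since
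$\tilde u_0=\psi+O(\delta\N/m)$, Lemma~\ref{lem:compare} gives
\[
 w_0=-S_2\psi/(X+B_2)+O(\delta\N/m),\qquad \N\asymp m|\psi| .
\]

Next insert \eqref{eq:V} and \eqref{eq:zero} into the first relation of
\eqref{eq:down}. Since $\Omega\lambda/\eps+s\lambda=\Omega^2/\eps-\eps s^2$,
we obtain at $x=0$
\[
 \Omega^2\psi/\eps=s\Pi+kT
 +O\bigl(|\Omega|(k|\eta|+|\fh(s)|)+\eps Lk^2\N\bigr).
\]
By \eqref{eq:up}, \eqref{eq:fluxbd}, and \eqref{eq:smallk}, we have
$k|\eta|+|\fh(s)|\ls L(\varrho^2+\eps^{1/2}\varrho)\N$. The error is therefore
$O(\delta k^2|\psi|)$. Lemma~\ref{lem:compare} now gives \eqref{eq:star}.
\end{proof}

\begin{proposition}\label{prop:surface}
There is no sequence of modes satisfying \eqref{eq:surf} and $k\ge\eps^{2/5}$.
\end{proposition}
\begin{proof}
If $\hat\Omega\to0$, then $\sigma\to1$, and \eqref{eq:star} contradicts
\eqref{eq:nostatic}. So $\tau\asymp\eps^{1/2}k$. It follows that
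$|b|\asymp\eps^{-1/4}k^{1/2}$, $m/|b|\to0$, and $\arg b\to\pi/4$. The
definition of $\delta$ gives
\begin{equation}\label{eq:margin}
 \delta=o(k\varrho/|b|),\qquad k\varrho/|b|=o(\varrho^2).
\end{equation}
Write \eqref{eq:star} as
\[
 \sigma^2+\sigma S_1/k-(1-S_2/k)=Q+O(\delta).
\]
By Proposition~\ref{prop:signs}, $S_1/k=O(\varrho)$, $1-S_2/k\asymp\varrho^2$,
and $Q=o(\varrho(|\sigma|+\varrho))$. Thus $\sigma/\varrho$ converges to a root
of a real quadratic whose roots have opposite signs. Since $\Rea\sigma>0$, it
is the positive root. Hence $\Rea\sigma\asymp\varrho$ and
$2\Rea\sigma+S_1/k\asymp\varrho$.

Take imaginary parts. Since $S_2$, $B_1$, and $B_2$ are positive,
\[
 -\Ima Q\ge ck\varrho/|b|-o(\varrho)|\Ima\sigma| .
\]
Also $\hat\Omega=i\tau/(\eps^{1/2}k)+\eps^{1/2}\sigma$ lies in the first
quadrant. So $\Ima\sigma^2\ge-C\delta$, and $\varrho\Ima\sigma\ge-C\delta$. We
conclude that $k\varrho/|b|\ls\delta$, contrary to \eqref{eq:margin}.
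\end{proof}

\section{Glancing frequencies}\label{sec:glance}
Assume now \eqref{eq:surf} and $k\le\eps^{2/5}$. By \eqref{eq:star} and
Proposition~\ref{prop:signs},
\[
 \tau=\eps^{1/2}k(1+o(1)),\qquad s=o(k).
\]
The error in \eqref{eq:star} is now too large to decide stability. We need a
relation whose inviscid part is exact.

\subsection{Removing the translation mode}
Normalize $\psi=1-v(0)$, so that $\N\asymp1$. Translation of the profile solves
the equations at $(\lambda,k)=0$, with
\[
 (r,u,\theta,G,\xi,J)=(-\rho',h,-\Theta',-h,1-v,h),\qquad
 w=\eta=q=F=T=H=0 .
\]
For $r,u,\theta,G,\xi,J$ and the functions $p$, $\tilde u$ built from them, a
superscript $\sharp$ denotes the difference between the mode and this solution.
Thus $\xi^\sharp(0)=0$. Put
\[
 q^\sharp=q-\lambda(\rho-1/\eps),\qquad T^\sharp=T-k(v-\eps),\qquad
 H^\sharp=H-\lambda\rho E,
\]
and $Z^\sharp=(q^\sharp,\Pi,T^\sharp,H^\sharp,u^\sharp,w,\theta^\sharp)$. These
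shifts cancel the terms of first order in $(\lambda,k)$ that translation
contributes to \eqref{eq:mass} and \eqref{eq:flux}. Hence $Z^\sharp$ satisfies
the hypotheses of Lemma~\ref{lem:tail} with $f_0=k$. By \eqref{eq:RH},
\begin{equation}\label{eq:jum}
 (q^\sharp,\Pi,T^\sharp,H^\sharp)(-\infty)
 =N\,(\lambda/\eps,\ 0,\ -k,\ a\lambda P_-).
\end{equation}

\begin{lemma}\label{lem:rem}
For $x\le0$,
$|u^\sharp|+|\xi^\sharp|+|\theta^\sharp|+|J^\sharp|\ls L^C\iota e^{x/2}$.
Moreover $\fl_1$, evaluated on $Z^\sharp(0)$, is $O(\eps k^3)$.
\end{lemma}
\begin{proof}
Consider \eqref{eq:tilde}, the equation for $J$ in \eqref{eq:lagr}, and the
definition of $H$, read as an equation for $\theta'$. The differences solve
these equations with $\lambda=k=0$ and $F=H=q=0$, up to sources that are
$O(L^C\iota e^{x/2})$ by \eqref{eq:smallk}. At $x=0$,
\begin{equation}\label{eq:usharp}
 \tilde u^\sharp=u^\sharp=\lambda\psi+v(J^\sharp-k\eta).
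\end{equation}
The relation for $\fl_2$ gives
$|\theta^\sharp(0)|\ls L^C\iota+|u^\sharp(0)|$.

Integrate the equations for $\tilde u^\sharp$ and $\theta^\sharp$ backward, and
those for $\xi^\sharp$ and $J^\sharp$ forward, in the weighted supremum norm.
The other three unknowns act on $\tilde u^\sharp$ only through $e_1$ and
\eqref{eq:usharp}, with a factor $O(\eps L^C)$, which can be absorbed. This
proves the first assertion. The second follows from Lemma~\ref{lem:tail}.
\end{proof}

\subsection{The corrected Lopatinski determinant}
Put $\fm=\mu-1/b$, so that $0\le\Rea\fm\le\frac34$ and $\Ima\fm\ge0$. Write
$y=e^x$, and define
\begin{gather*}
 g=\frac{\mathfrak e-y+y^2/2}{1-y},\qquad c_*=c_0-c_1\fm,\\
 c_0=1-\frac\nu2-\int_0^1g\,dy,\qquad
 c_1=\frac57-\frac43\int_0^1gy^{1/3}\,dy .
\end{gather*}

\begin{lemma}\label{lem:glance}
Let $\varsigma=(\gamma K-\eps)s-\lambda$ and $\varkappa=\gamma K/(\eps M^2)>0$.
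Then $\Ima\varsigma^2=\tau k^2(1+o(1))$, and
\begin{equation}\label{eq:lop}
 \varsigma^2+2\lambda\varsigma+\varkappa\lambda^2
 +(\varsigma+\lambda)k^2(2\fm-1)+k^4(\fm-1)-a\lambda k^2c_*=o(\tau k^2).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:flux} and Lemma~\ref{lem:rem}, $T=-ky+O(k\eps^{1/4}e^{x/2})$. By
\eqref{eq:down}, $w_0=-k/(\mu b)+O(k\eps^{1/4})$. The equation for $w$ then
gives
\[
 w=k\bigl(-y+\tfrac43\fm y^{4/3}\bigr)+O(k\eps^{1/4}e^{x/2}),\qquad
 \int_{-\infty}^0w=k(\fm-1)+O(k\eps^{1/4}).
\]
All integrals below are over $x<0$. Since $\xi^\sharp(0)=0$, we have
$\int r^\sharp=-k\int\rho\eta=O(L^2k^2)$. Integrating $P'\xi^\sharp$ by parts
gives $\int p^\sharp=O(\eps L^C\iota)$. With \eqref{eq:usharp}, this yields
\[
 \int G^\sharp=\int p^\sharp-u^\sharp(0)-k\int w
 =-\lambda-k^2(\fm-1)+O(\eps^{1/4}\iota).
\]
The mass equation and \eqref{eq:flux} give the exact identity
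$(kT^\sharp-\lambda q^\sharp)'=k^2G^\sharp+\lambda^2r^\sharp$. Integrating from
the values \eqref{eq:jum}, we find at $x=0$
\begin{align*}
 kT^\sharp-\lambda q^\sharp
 &=-N(k^2+\lambda^2/\eps)-\lambda k^2-k^4(\fm-1)+O(\eps^{1/4}k^2\iota),\\
 \Pi&=-k^2(2\fm-1)+O(\eps^{1/4}k^2),\\
 \eps q^\sharp&=\lambda N+O(\eps Lk^2),\qquad
 u^\sharp-\eps q^\sharp=O(\eps L^C\iota),\\
 H^\sharp&=a\lambda P_-N-ak^2c_*+O(\eps^{1/4}k^2+L^C\tau\iota).
\end{align*}
For the last line, Lemma~\ref{lem:profile} allows us to replace $\int\theta$ by
$-a/2$, $\rho E$ by $ag$, and $\Sigma-3h$ by $-2y$. The remaining integral is
\[
 \int\bigl((g-2y)w+(1-y)(w-T)\bigr)\,dx
 =k\bigl(c_*+\nu/2\bigr)+O(k\eps^{1/4}).
\]

Let $\mathsf e$ denote any quantity of size $O(\eps^{1/4}k^2(\iota+|s|))$, and
put $K_1=\gamma K$. Since $K-P_-=N$, the function $\fh(s)$ takes the value
\[
 -a\lambda N^2-ak^2c_*+O\bigl(\eps^{1/4}k^2+L^C\iota(\tau+|s|)\bigr)
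\]
on $Z^\sharp(0)$. Also $\varphi/(1-\nu\varphi)=\Omega/K_1+O(\tau^2)$. The
relation for $\fl_1$ becomes
\begin{equation}\label{eq:pre}
 N\Bigl(k^2+\frac{\lambda^2}\eps+2s\lambda-\frac{aN\lambda\Omega}{K_1}\Bigr)
 +\lambda k^2+sk^2(2\fm-1)+k^4(\fm-1)-a\lambda k^2c_*=\mathsf e .
\end{equation}
By Lemma~\ref{lem:roots}, $\Omega^2/\eps=K_1z-\lambda k^2+\mathsf e$. Completing
the square in $s$ gives
\begin{equation}\label{eq:sq}
 \varsigma^2=K_1\bigl(\lambda^2/\eps+(K_1-\eps)k^2\bigr)+\lambda k^2+\mathsf e .
\end{equation}
Use this to eliminate $k^2$ from the large bracket in \eqref{eq:pre}. We have
$(K_1-\eps)\Omega=K_1\lambda+\eps\varsigma$ and, by \eqref{eq:RH},
$K_1=1+\Gamma N/2$. The bracket multiplied by $K_1(K_1-\eps)$ therefore equals
\[
 \varsigma^2+2\lambda\varsigma+K_1\bigl(1-\tfrac12aN\bigr)\lambda^2
 -\lambda k^2+\mathsf e .
\]
Since $K_1(K_1-\eps)/N=1+O(\eps)$, this proves \eqref{eq:lop} with right side
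$\mathsf e$. That equation forces $|\varsigma|\ls\iota$, and hence
$|s|\ls\iota$. Because $\iota\ls\eps^{-1/10}\tau$, we get
$\mathsf e=o(\tau k^2)$. The imaginary part of \eqref{eq:sq} gives the
remaining assertion.
\end{proof}

The first three terms of \eqref{eq:lop} are the inviscid Lopatinski
determinant. The coefficient $\varkappa$ tends to zero as $M\to\infty$, and the
next proof uses only its sign.

\begin{proposition}\label{prop:glance}
There is no sequence of modes satisfying \eqref{eq:surf} and $k\le\eps^{2/5}$.
\end{proposition}
\begin{proof}
Write $\fm=\fm_1+i\fm_2$. We first bound $c_*$. The numerator $f$ of $g$ solves
$\nu f'=f+(1-\nu)y(1-y)$ with $f(0)=0$. Thus $g$ has the sign of $\nu-1$, and
$|g|\le|1-\nu|(1-y)/(2\nu)$. If $\nu\le1$, then $c_0\le1$ and $c_1\ge5/7$, and
\[
 (2-\tfrac{10}7\fm_1)^2\le\tfrac23+4(1-\fm_1)^2 .
\]
If $\nu\ge1$, then $c_0\le1/2$ and $c_1>0$. Since $\fm_1\le3/4$, in both cases
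\begin{equation}\label{eq:cbound}
 \Ima c_*\le0,\qquad
 \max\{0,2\Rea c_*\}^2\le\tfrac34+4(1-\fm_1)^2 .
\end{equation}

Put $\omega=\tau/k^2$ and $\varsigma/k^2=\Xi_1+i\Xi_2$. Since $\Rea s>0$ and
$\lambda$ is imaginary, $\Xi_1>0$. By Lemma~\ref{lem:glance},
$2\Xi_1\Xi_2=\omega(1+o(1))$, so $\Xi_2>0$. The imaginary part of
\eqref{eq:lop} is
\[
 (\Xi_2+\omega)(2\Xi_1+2\fm_1-1)+(2\Xi_1+1)\fm_2
 =\omega\bigl(a\Rea c_*+o(1)\bigr).
\]
Since $a\le2+o(1)$, this gives
\begin{equation}\label{eq:imag}
 2\Xi_1+2\fm_1-1\le\max\{0,2\Rea c_*\}+o(1).
\end{equation}
In particular $\Xi_1$ is bounded, and so $\Xi_2\gtrsim\omega$. The real part of
\eqref{eq:lop} is
\[
 \Xi_1^2+(2\fm_1-1)\Xi_1+\fm_1-1
 =\Xi_2^2+2\omega\Xi_2+\varkappa\omega^2+2(\Xi_2+\omega)\fm_2
 -a\omega\Ima c_*+o(\omega).
\]
The right side is at least $c\omega^2-o(\omega)\ge-o(1)$. The quadratic on the
left has roots of opposite signs, and $\Xi_1>0$. Therefore
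\[
 2\Xi_1+2\fm_1-1\ge\sqrt{1+4(1-\fm_1)^2}-o(1).
\]
This contradicts \eqref{eq:imag} and \eqref{eq:cbound}.
\end{proof}

\section{Continuation and nonlinear stability}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:high1}, there is a constant $\Lambda$ such that for
small $\eps$ every mode satisfies $|\lambda|\le\Lambda(1+\eps^{1/2}k)$. By
Proposition~\ref{prop:high2}, for small $\eps$ there is no mode with
$k\ge\eps^{-9/10}$.

A sequence of modes with imaginary $\lambda$ and $\eps\to0$ would thus satisfy
\eqref{eq:range}. A subsequence would have $\eps^{1/2}k/\tau\to0$, or
$\eps^{1/2}k\gtrsim1$, or would satisfy \eqref{eq:surf}. These cases are
excluded by Propositions~\ref{prop:fast}, \ref{prop:short}, \ref{prop:surface},
and~\ref{prop:glance}. Hence there is $\eps_0$ such that all of these
exclusions hold when $\eps<\eps_0$.

Fix such a shock. By Lemma~\ref{lem:split}, its Evans function
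$\mathcal D(\lambda,k)$ is defined and continuous for $\Rea\lambda\ge0$ and
$(\lambda,k)\ne0$. It is analytic in $\lambda$, and its zeros are the
frequencies of modes. For $k>0$ the zeros are bounded locally uniformly in $k$,
and none lies on the imaginary axis. By the argument principle, their number in
$\Rea\lambda>0$ is independent of $k>0$. It is zero for large $k$, and
therefore for every $k>0$.

Finally, $\mathcal D(\cdot,0)$ does not vanish for large $\lambda$. By
Hurwitz's theorem it has no zero in $\Rea\lambda>0$, and its nonzero imaginary
zeros have already been excluded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use Zumbrun's stability theorem \cite{Z1,Z2}, whose structural hypotheses
hold for the ideal-gas system \eqref{eq:ns}; see also \cite{Ng,HLZ2}. It gives
the stated conclusion for a planar Lax shock layer under three conditions. The
linearized equations have no mode with $\Rea\lambda\ge0$ and
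$(\lambda,\mathbf k)\ne0$, the profile is a transverse connection, and the
underlying Euler shock satisfies the uniform Lopatinski condition.

The first condition is Theorem~\ref{thm:main}. The second holds because the
profile joins a repelling node to a saddle in the plane \cite{Gi}. The third
holds for a polytropic ideal gas at every finite Mach number \cite{Er,Ma}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Er} J.~J. Erpenbeck, \emph{Stability of step shocks}, Phys. Fluids
\textbf{5} (1962), 1181--1187.
\bibitem{Fr} N.~C. Freeman, \emph{A theory of the stability of plane shock
waves}, Proc. Roy. Soc. London Ser. A \textbf{228} (1955), 341--362.
\bibitem{FS} H.~Freist\"uhler and P.~Szmolyan, \emph{Spectral stability of
small-amplitude viscous shock waves in several space dimensions}, Arch. Ration.
Mech. Anal. \textbf{195} (2010), 353--373.
\bibitem{FR} E.~Frieman and M.~Rotenberg, \emph{On hydromagnetic stability of
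stationary equilibria}, Rev. Modern Phys. \textbf{32} (1960), 898--902.
\bibitem{Gi} D.~Gilbarg, \emph{The existence and limit behavior of the
one-dimensional shock layer}, Amer. J. Math. \textbf{73} (1951), 256--274.
\bibitem{GMWZ} O.~Gu\`es, G.~M\'etivier, M.~Williams, and K.~Zumbrun,
\emph{Navier--Stokes regularization of multidimensional Euler shocks}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{39} (2006), 75--175.
\bibitem{HP} W.~D. Hayes and R.~F. Probstein, \emph{Hypersonic Flow Theory},
Academic Press, New York, 1959.
\bibitem{Ho} D.~Hoff, \emph{Global solutions of the Navier--Stokes equations
for multidimensional compressible flow with discontinuous initial data},
J. Differential Equations \textbf{120} (1995), 215--254.
\bibitem{HX} F.~Huang and L.~Xu, \emph{Nonlinear stability of planar shock waves
for the Navier--Stokes--Fourier equations in $\R^3$}, arXiv:2611.11383 (2026).
\bibitem{Hu} J.~Humpherys, \emph{Spectral stability for strong ideal-gas shock
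layers}, arXiv:2610.22660 (2026).
\bibitem{HLaZ} J.~Humpherys, O.~Lafitte, and K.~Zumbrun, \emph{Stability of
isentropic Navier--Stokes shocks in the high-Mach number limit}, Comm. Math.
Phys. \textbf{293} (2010), 1--36.
\bibitem{HLZ1} J.~Humpherys, G.~Lyng, and K.~Zumbrun, \emph{Spectral stability
of ideal-gas shock layers}, Arch. Ration. Mech. Anal. \textbf{194} (2009),
1029--1079.
\bibitem{HLZ2} J.~Humpherys, G.~Lyng, and K.~Zumbrun, \emph{Multidimensional
stability of large-amplitude Navier--Stokes shocks}, Arch. Ration. Mech. Anal.
\textbf{226} (2017), 923--973.
\bibitem{Ma} A.~Majda, \emph{The stability of multidimensional shock fronts},
Mem. Amer. Math. Soc. \textbf{41} (1983), no.~275.
\bibitem{Ng} T.~Nguyen, \emph{Stability of multi-dimensional viscous shocks for
symmetric systems with variable multiplicities}, Duke Math. J. \textbf{150}
(2009), 577--614.
\bibitem{WW} T.~Wang and Y.~Wang, \emph{Nonlinear stability of planar viscous
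shock wave to three-dimensional compressible Navier--Stokes equations},
arXiv:2204.09428 (2022).
\bibitem{Z1} K.~Zumbrun, \emph{Stability of large-amplitude shock waves of
compressible Navier--Stokes equations}, with an appendix by H.~K. Jenssen and
G.~Lyng, Handbook of Mathematical Fluid Dynamics, Vol.~III, North-Holland,
Amsterdam, 2004, 311--533.
\bibitem{Z2} K.~Zumbrun, \emph{Planar stability criteria for viscous shock waves
of systems with real viscosity}, Hyperbolic Systems of Balance Laws, Lecture
Notes in Math. 1911, Springer, Berlin, 2007, 229--326.
\bibitem{ZS} K.~Zumbrun and D.~Serre, \emph{Viscous and inviscid stability of
multidimensional planar shock fronts}, Indiana Univ. Math. J. \textbf{48}
(1999), 937--992.
\end{thebibliography}
\end{document}
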